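\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\ini}{in}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}

\title{The diagonal of intersections of a cubic with quadrics}
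\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $r\geq 8$. We prove that in every sufficiently large dimension a very general intersection of one cubic and $r$ quadrics, in characteristic $0$ or $2$, has no decomposition of the diagonal. As a consequence, among very general complex complete intersections of dimension at least $562$ that are not cut out by quadrics, at most eight multidegrees can have such a decomposition. The proof is an explicit degeneration to an affine quadric bundle over a torus in characteristic $2$, on which a symbol in Milnor $K$-theory detects the diagonal.
\end{abstract}

\maketitle

\section{Introduction}

A general complex complete intersection of fixed multidegree is unirational once its dimension is large enough, see \cite{PS92}. In the spirit of the L\"uroth problem, one would like to know whether it also comes close to being rational. This does happen for quadrics: a general intersection of $r$ quadrics of large dimension contains a linear space of dimension $r-1$, and projection from that space is birational.

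A variety $X$ is called \emph{stably rational} if its product with some projective space is rational, and \emph{retract rational} if some dominant rational map from a projective space to $X$ has a rational section. For smooth projective varieties,
$$
\text{rational}\Longrightarrow\text{stably rational}\Longrightarrow\text{retract rational}\Longrightarrow\text{decomposition of the diagonal}.
$$
The last property, recalled in Section~\ref{sec:dec}, says that $\CH_0(X_L)=\Z$ for every extension $L$ of the ground field. Disproving it therefore disproves all four.

Voisin \cite{Voi15} showed how to do this by degeneration, and her method was extended by Colliot-Th\'el\`ene and Pirutka \cite{CTP16}. Totaro \cite{Tot16} combined it with Koll\'ar's reduction to positive characteristic \cite{Kol95}. Schreieder \cite{Sch19} used quadric bundles with a symbol of top degree on the base to reach hypersurfaces whose dimension is exponential in the degree. Recently the restriction on the dimension was removed, by Hotchkiss \cite{Hot26} for hypersurfaces of degree at least five and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ26} for quartics. Liang and Xu \cite{LX26} study complete intersections in products of projective spaces.

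Equations of degree at most three leave much less room for such constructions. Very general cubic threefolds were treated by Engel, de Gaay Fortman and Schreieder \cite{EFS25}. Nicaise and Ottem \cite{NO22} proved stable irrationality for $(2,3)$ fourfolds and $(3,3)$ fivefolds. Skauli \cite{Ska23} and Lange and Skauli \cite{LSk23} then excluded a decomposition of the diagonal in these two cases, the latter using the obstruction of Pavic and Schreieder \cite{PS23}; see also \cite{FL25}. General multidegrees are considered by Chatzistamatiou and Levine \cite{CL17}, in \cite{NO22}, and by Lange and Zhang \cite{LZ25}. All three papers bound the dimension in terms of the multidegree. For instance, when all degrees are at most three, \cite[Theorem 1.2]{LZ25} requires the Fano index to be at most two.

We show that one cubic equation and a fixed number of quadrics suffice to exclude a decomposition of the diagonal in arbitrarily large dimension.

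\begin{theorem}\label{thm:main}
Let $k$ be an uncountable algebraically closed field of characteristic $0$ or $2$, and let $r\geq 8$ and $n\geq 562$. If $X\subset\PP^{n+r+1}_k$ is a very general intersection of a cubic and $r$ quadrics, then no odd multiple of the diagonal of $X$ admits a decomposition. In particular, $X$ is not universally $\CH_0$-trivial, and it is neither retract rational nor stably rational.
\end{theorem}

The first step of the proof also handles the multidegrees of codimension at least two with two equations of degree at least three, or with one of degree at least four. Together with the known results for hypersurfaces, this leaves a finite list.

\begin{cor}\label{cor:main}
Let $X$ be a very general complete intersection of dimension $n\geq 562$ over an uncountable algebraically closed field of characteristic $0$, with all equations of degree at least two. If $X$ admits a decomposition of the diagonal, then either $X$ is an intersection of quadrics, or $X$ is the intersection of one cubic with at most seven quadrics.
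\end{cor}

We do not settle the eight multidegrees in the second alternative, which include cubic hypersurfaces. The argument also gives nothing in odd characteristic.

Several ingredients are adapted from earlier work. The obstruction in Section~\ref{sec:obstruction} is a characteristic $2$ version of the one in \cite{Sch19}, evaluated by the pairing of Merkurjev \cite{Mer08}. The use of non-proper families follows Lange and Schreieder \cite{LS24} and \cite{LZ25}. The idea of obtaining a quadric bundle by rescaling the normal coordinates of a monomial embedding with different weights appears in \cite{BBPZ26}, where each term of the quadratic form comes from a product of two quadrics. Such products are not available in degree three. Our main device for replacing them is a set of thirteen monomials which a single cubic equation can copy onto arbitrarily many variables (Lemmas~\ref{lem:P} and~\ref{lem:C1}).

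Section~\ref{sec:prelim} contains the obstruction and the specialization argument. In Section~\ref{sec:main} we first degenerate a quintic hypersurface of a special shape. We then imitate this degeneration with one cubic and eight quadrics, compute the special fibre, and apply the obstruction to it.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and notations}
Schemes over a field or a ring are separated and of finite type. A complete intersection is \emph{very general} if the coefficients of its equations are algebraically independent over the prime field. Over an uncountable field this excludes a countable union of proper closed subsets of the parameter space. We say that a multidegree $(d_1,\dots,d_q)$ \emph{dominates} $(d'_1,\dots,d'_{q'})$ if $q\geq q'$ and, after reordering, $d_i\geq d_i'$ for all $i\leq q'$.

A \emph{monomial} in variables $\xi_1,\dots,\xi_\rho$ is a Laurent monomial with coefficient $1$. We identify it with its exponent vector in $\Z^\rho\subset\mathbb{R}^\rho$ when we speak of convex hulls. Its \emph{class} is the image of this vector in $(\Z/2)^\rho$. We write $[i,l]=\{i,i+1,\dots,l\}$.

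\subsection{Decomposition of the diagonal}\label{sec:dec}
Let $X$ be a smooth projective variety of dimension $n\geq1$ and let $e\geq1$. The multiple $e\Delta_X$ of the diagonal \emph{admits a decomposition} if
$$
e[\Delta_X]=[X\times z]+[\Xi]\in\CH_n(X\times X),
$$
where $z$ is a zero-cycle and no component of $\Xi$ dominates the first factor. For $e=1$ this is equivalent to universal $\CH_0$-triviality \cite[Proposition 1.4]{CTP16}, and it holds if $X$ is retract rational \cite[Lemma 7.5]{Sch21}.

We need a version for non-proper schemes, similar to the relative torsion order of \cite{LS24}.

\begin{definition}
A smooth scheme $Y$ of pure dimension $n\geq1$ over a field $k$ \emph{satisfies} (D) if there are an odd integer $e$, a field extension $k'/k$, and closed subsets $Z,F\subset Y_{k'}$ with $\dim Z<n$ and $\dim F\leq0$, such that $e[\Delta_Y]$ restricts to zero in
$$
\CH_n\big((Y_{k'}\setminus Z)\times_{k'}(Y_{k'}\setminus F)\big).
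$$
\end{definition}

Whether (D) holds is unchanged by extending the ground field, and (D) passes to open subschemes. If an odd multiple of $\Delta_X$ admits a decomposition, then $X$ satisfies (D).

\subsection{An obstruction in characteristic two}\label{sec:obstruction}
For a field $E$ let $K_j(E)$ be its $j$-th Milnor $K$-group. We use residue maps $\partial_v$, norm maps, and the following two facts.

The first is the reciprocity law. If $E$ is a function field in one variable over $L$, then
\begin{equation}\label{eq:rec}
\sum_v N_{\kappa(v)/L}\circ\partial_v=0\colon K_{j+1}(E)\longrightarrow K_j(L),
\end{equation}
where $v$ runs over the normalized discrete valuations of $E$ that are trivial on $L$; see \cite[Theorem 1.4 and Proposition 2.2]{Ros96}.

The second is Kato's theorem that in characteristic $2$ the map $\operatorname{dlog}\colon K_j(E)/2\to\Omega^j_E$ is injective; see \cite{Kat82} and \cite[Theorem 2.1]{BK86}. Thus $\{a_1,\dots,a_j\}$ is nonzero modulo $2$ if and only if $da_1\wedge\dots\wedge da_j\neq0$. This holds if and only if the $a_i$ are \emph{$2$-independent}, meaning that the $2^j$ squarefree products of the $a_i$ are linearly independent over $E^2$.

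Elements that are $2$-independent are algebraically independent over $\F_2$. Indeed, write a nonzero relation of minimal degree as a sum of distinct squarefree monomials times squares of polynomials. Each of these polynomials is then a relation of smaller degree, which is a contradiction.

\begin{proposition}\label{prop:obstruction}
Let $z_0,\dots,z_M$ and $\mu$ be monomials in $\xi_1,\dots,\xi_\rho$, where $\rho\geq1$, and let $\Gamma$ be a finite set of monomials. Assume that
\begin{enumerate}
\item the classes of $z_0,\dots,z_M$ are pairwise distinct, and none of them is the class of an element of $\Gamma$;
\item the monomial $\mu^2/z_0$ lies in the interior of the convex hull of $\Gamma$ in $\mathbb{R}^\rho$.
\end{enumerate}
Then the $\F_2$-scheme
$$
Y=\Big\{\sum_{i=0}^M z_iw_i^2+\mu w_0+\sum_{\gamma\in\Gamma}\gamma=0\Big\}\subset\Gm^\rho\times\A^{M+1}
$$
is smooth and does not satisfy \textup{(D)}.
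\end{proposition}

The key point is that the symbol $\{\xi_1,\dots,\xi_\rho\}$ receives no contribution from infinity.

\begin{lemma}\label{lem:boundary}
Let $E$ be a field of characteristic $2$ with a discrete valuation $v$, valuation ring $\cO_v$ and residue field $\kappa$. Let $(\xi,w)\in Y(E)$ and $\varphi\in E^*$. If $\partial_v\{\varphi,\xi_1,\dots,\xi_\rho\}\neq0$ in $K_\rho(\kappa)/2$, then $(\xi,w)\in Y(\cO_v)$.
\end{lemma}

\begin{proof}
Choose a uniformizer $\pi$ and let $\tau$ be an indeterminate. Define a homomorphism $\ini\colon E^*\to\kappa(\tau)^*$ by $\ini(u\pi^i)=\bar u\tau^i$ for units $u$. The explicit formula for residues gives
$$
\partial_v\{\varphi,\xi_1,\dots,\xi_\rho\}=\partial_\tau\{\ini\varphi,\ini\xi_1,\dots,\ini\xi_\rho\}.
$$
Hence $\{\ini\xi_1,\dots,\ini\xi_\rho\}$ is nonzero modulo $2$, and the $\ini\xi_i$ are $2$-independent in $\kappa(\tau)$.

Put $\sigma=\sum z_iw_i^2+\sum\gamma\in E$, and let $\nu$ be the smallest valuation of any of its summands. We claim that $v(\sigma)=\nu$. To see this, apply $\ini$ to the summands of valuation $\nu$ and group the results by class. By (1), a nonempty group consists either of a single term $\ini(z_iw_i^2)$, or of distinct monomials in the algebraically independent elements $\ini\xi_i$. In both cases its sum is the squarefree monomial of that class times a nonzero square. By $2$-independence the sum over all groups is nonzero, which proves the claim.

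The equation of $Y$ reads $\sigma=\mu w_0$. Thus $w_0\neq0$ and
$$
v(\mu)+v(w_0)=\nu\leq v(z_0)+2v(w_0).
$$
This gives $v(w_0)\geq v(\mu/z_0)$, and therefore
$$
v(\gamma)\geq\nu\geq v(\mu^2/z_0)\qquad\text{for all }\gamma\in\Gamma.
$$
On monomials, $v$ is a linear function of the exponent vector. By (2) this function is zero. So the $\xi_i$ are units and $\nu\geq0$, and hence $v(w_i)\geq0$ for all $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:obstruction}]
The derivative of the equation with respect to $w_0$ is the unit $\mu$. Hence $Y\to\Gm^\rho$ is smooth, and it is clearly surjective.

For a field $L$ of characteristic $2$, define a homomorphism $\Psi$ from the zero-cycles on $Y_L$ to $K_\rho(L)/2$ by
$$
\Psi(y)=N_{\kappa(y)/L}\{\xi_1(y),\dots,\xi_\rho(y)\}
$$
for closed points $y$. Let $D\subset Y_L$ be a closed integral curve and let $\varphi\in L(D)^*$. Apply \eqref{eq:rec} to $\{\varphi,\xi_1,\dots,\xi_\rho\}$. If $v$ has a centre $y$ on $D$, then the $\xi_i$ are units at $v$, so $v$ contributes $v(\varphi)[\kappa(v):\kappa(y)]\Psi(y)$. These contributions add up to $\Psi(\divisor\varphi)$. All other valuations contribute zero modulo $2$, by Lemma~\ref{lem:boundary}. Thus $\Psi$ factors through $\CH_0(Y_L)$.

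Suppose that $Y$ satisfies (D). We may take $k'$ to be algebraically closed. Let $L$ be the function field of a component of $Y_{k'}$, and let $\delta\in Y(L)$ be its generic point. Restricting the relation in (D) to this generic point of the first factor and using the localization sequence, we obtain
$$
e\delta=\sum n_iy_i\in\CH_0(Y_L)\qquad\text{with }y_i\in Y(k').
$$
Every element of $k'$ is a square, so $\Psi(y_i)=0$. On the other hand, $d\xi_1\wedge\dots\wedge d\xi_\rho\neq0$ in $\Omega^\rho_{L/k'}$ because $Y\to\Gm^\rho$ is smooth. As $e$ is odd, $\Psi(e\delta)=\{\xi_1,\dots,\xi_\rho\}\neq0$. This is a contradiction.
\end{proof}

\subsection{Specializations}
The next lemma is a variant of \cite[Lemma 3.8]{LS24}.

\begin{lemma}\label{lem:sp}
Let $\cY\to\mathcal M$ be a smooth morphism of relative dimension $n\geq1$ to a noetherian scheme, and let $b_0\in\mathcal M$ lie in the closure of $b_1\in\mathcal M$. If $\cY_{b_1}$ satisfies \textup{(D)}, then so does $\cY_{b_0}$.
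\end{lemma}

\begin{proof}
We may assume that $b_0\neq b_1$. The subsets $Z,F$ and the rational equivalence in (D) are defined over a finitely generated extension $K$ of $\kappa(b_1)$. By \cite[7.1.7]{EGA2} there is a discrete valuation ring $R$ with fraction field $K$ such that $\Spec K\to\mathcal M$ extends to $\Spec R$ and sends the closed point to $b_0$. The closures $\mathcal Z,\mathcal F\subset\cY_R$ of $Z,F$ have special fibres of dimension less than $n$ and at most $0$, respectively. Now apply the specialization map of \cite[\S20.3]{Ful98}, which does not require properness, to $(\cY_R\setminus\mathcal Z)\times_R(\cY_R\setminus\mathcal F)$. It sends the class of the diagonal to the class of the diagonal, because the relative diagonal is flat over $R$.
\end{proof}

\begin{lemma}\label{lem:verygeneral}
Let $f_1,\dots,f_q$ be polynomials in $n+q$ variables over a field of characteristic $2$, with $\deg f_i\leq d_i$. Suppose that their zero scheme has a smooth open subscheme of pure dimension $n\geq1$ which does not satisfy \textup{(D)}. Let $X$ be a very general complete intersection of dimension $n$ in characteristic $0$ or $2$ whose multidegree dominates $(d_1,\dots,d_q)$. Then no odd multiple of $\Delta_X$ admits a decomposition.
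\end{lemma}

\begin{proof}
After increasing the $d_i$ and adding new variables together with equations setting them to zero, we may assume that $X$ has multidegree $(d_1,\dots,d_q)$. Let $\mathcal M$ be the affine space over $\Z$ parametrizing tuples of polynomials of degrees at most $d_1,\dots,d_q$. Let $\cY\subset\mathcal M\times\A^{n+q}$ be the open part of the universal zero scheme on which the Jacobian matrix has rank $q$. Then $\cY\to\mathcal M$ is smooth of relative dimension $n$.

By assumption, the fibre over some point $b_0\in\mathcal M_{\F_2}$ does not satisfy (D). The dehomogenized equations of $X$ define the generic point of $\mathcal M$ or of $\mathcal M_{\F_2}$, and $b_0$ lies in the closure of both. By Lemma~\ref{lem:sp}, the open subset $X\cap\A^{n+q}$ does not satisfy (D). Hence neither does $X$.
\end{proof}

\section{Very general intersections of a cubic with eight quadrics}\label{sec:main}

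All constructions in this section take place over $\F_2(t)$. We begin with an outline.

In characteristic $2$ we have $zu^2+zf^2=z(u+f)^2$. If an equation contains $t^{-2\alpha}(zu^2+zf^2)$, then the substitution $u=f+t^\alpha w$ turns this summand into $zw^2$. In the limit $t\to0$ the coordinate $u$ becomes the function $f$, and we obtain one term of a quadratic form as in Proposition~\ref{prop:obstruction}. By repeating this step we can make a coordinate specialize to a monomial of high degree, as condition (2) of that proposition demands. There are two difficulties. The coefficients $z$ must have distinct classes, and the terms $zf^2$ must be expressed in low degree.

In Section~\ref{sec:quintic} we collect all the terms $zf^2$ in a single product $AB$ of a cubic and a quadric. One quadratic equation $\lambda=B$ then replaces $AB$ by the quartic $\lambda A$. To write this as a cubic, we give every coordinate $u$ companions that specialize to $pu$, where $p$ runs through a fixed set $P$ of monomials, some of which involve $\lambda$. Seven quadrics produce the companions of the constant $1$. The cubic then produces the companions of each coordinate from those of the preceding one, so the number of quadrics does not grow with the dimension.

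\subsection{A family of quintic hypersurfaces}\label{sec:quintic}
Fix $m\geq7$. For $1\leq l\leq m$, let $\mathcal C_l$ be the sequence of subsets of $[1,m]$ that starts with $\{l\}$ and continues with the sets
$$
\{j\}\cup[i,l],\qquad 1\leq j<i\leq l,
$$
ordered by decreasing $i$ and, for fixed $i$, by increasing $j$. It has $1+\binom l2$ distinct terms. For example, $\mathcal C_4$ is
$$
\{4\},\ \{1,4\},\ \{2,4\},\ \{3,4\},\ \{1,3,4\},\ \{2,3,4\},\ \{1,2,3,4\}.
$$
Let $\cS$ consist of all terms of $\mathcal C_m$ and, for each $l<m$, of an initial segment of $\mathcal C_l$ with at least $l$ terms. Put $N=|\cS|$.

The number $N$ can take every value from $m^2-m+1$ to $m+\binom{m+1}{3}$. Since $\binom{m+1}3\geq m^2$ for $m\geq7$, these intervals cover all integers $N\geq43$.

Whenever we write $S=\{j\}\cup G$, we mean that $|S|\geq2$, $j=\min S$ and $G=S\setminus\{j\}$. In this situation we put
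$$
S^-=\{j-1\}\cup G\quad\text{if }j\geq2,\qquad S^-=G\quad\text{if }j=1.
$$
For $S\in\cS$, the set $S^-$ is the term immediately before $S$ in its sequence. We record three consequences.
\begin{enumerate}
\item[(S1)] The family $\cS$ contains all singletons, all pairs $\{j-1,j\}$ with $2\leq j\leq m$, and $[1,m]$.
\item[(S2)] If $S=\{j\}\cup G\in\cS$, then $G\in\cS$ and $S^-\in\cS$. Hence for each $G\in\cS$ there is an integer $0\leq\ell(G)<\min G$ such that, for $1\leq j<\min G$, we have $\{j\}\cup G\in\cS$ if and only if $j\leq\ell(G)$.
\item[(S3)] The map $S\mapsto S^-$ is injective on the members of $\cS$ with at least two elements. Its values are different from $\emptyset$ and $[1,m]$.
\end{enumerate}

Take a variable $u_S$ for each $S\in\cS$. Write
$$
x_j=u_{\{j\}},\qquad x^S=\prod_{j\in S}x_j,\qquad h=x_1\cdots x_m.
$$
For $j=1$ the symbol $\{j-1,j\}$ is to be read as $\{1\}$. Put $\theta_j=5^{m-j}$, and for $S=\{j\}\cup G\in\cS$ put $\alpha_S=2\theta_j-\theta_{\ell(G)}$. Since $\ell(G)\geq j$, we have
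\begin{equation}\label{eq:alpha}
\theta_j\leq\alpha_S<2\theta_j.
\end{equation}
Define
\begin{align*}
A&=\sum_{G\in\cS,\ \ell(G)\geq1}t^{2\theta_{\ell(G)}-4\theta_1}\,u_G^3,\\
B&=\sum_{j=1}^{m-1}t^{4\theta_1-4\theta_j}\,u_{\{j-1,j\}}\,x_j,\\
H&=\sum_{S\in\cS,\ |S|\geq2}t^{-2\alpha_S}\,u_{S^-}u_S^2.
\end{align*}
We introduce new coordinates $w_S$, for $|S|\geq2$, by
\begin{equation}\label{eq:subu}
u_S=u_Gx_j+t^{\alpha_S}w_S,\qquad S=\{j\}\cup G\in\cS.
\end{equation}
This is a triangular change of coordinates over $\F_2(t)$. By induction on $|S|$, each $u_S$ lies in $\F_2[t,x,w]$ and is congruent to $x^S$ modulo $t$.

\begin{lemma}\label{lem:core}
Both $B$ and $AB+H$ lie in $\F_2[t,x,w]$, and
$$
B\equiv x_1^2,\qquad AB+H\equiv\sum_{|S|\geq2}x^{S^-}w_S^2\pmod t.
$$
\end{lemma}

\begin{proof}
The assertion about $B$ is immediate. The terms of $AB$ are
$$
t^{2\theta_{\ell(G)}-4\theta_j}\,u_G^3\,u_{\{j-1,j\}}\,x_j.
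$$
If $j>\ell(G)$, then $\theta_{\ell(G)}\geq5\theta_j$ and the exponent of $t$ is positive. By (S2), the remaining terms correspond bijectively to the sets $S=\{j\}\cup G\in\cS$, and the exponent of such a term is $-2\alpha_S$. Add to it the term of $H$ indexed by $S$. Since $u_S^2=u_G^2x_j^2+t^{2\alpha_S}w_S^2$, the sum is
$$
u_{S^-}w_S^2+t^{-2\alpha_S}u_G^2x_j\big(u_Gu_{\{j-1,j\}}+u_{S^-}x_j\big).
$$
For $j=1$ the expression in parentheses is zero. For $j\geq2$, equation \eqref{eq:subu} shows that it equals
$$
t^{\alpha_{\{j-1,j\}}}u_Gw_{\{j-1,j\}}+t^{\alpha_{S^-}}x_jw_{S^-}.
$$
Both $\{j-1,j\}$ and $S^-$ have minimum $j-1$. By \eqref{eq:alpha}, both exponents are therefore at least $\theta_{j-1}=5\theta_j>2\alpha_S$.
\end{proof}

Let $\cV=\{\emptyset,\{1\},\dots,\{m\},[1,m]\}$.

\begin{lemma}\label{lem:interior}
The monomial $h$ lies in the interior of the convex hull of $\{(x^S)^2:S\in\cV\}$ in $\mathbb{R}^m$.
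\end{lemma}

\begin{proof}
Let $v$ be a nonzero linear function on $\mathbb{R}^m$. We must find $S\in\cV$ with $2v(x^S)<v(h)$. If $v(h)>0$, take $S=\emptyset$. If $v(h)<0$, take $S=[1,m]$. If $v(h)=0$, then $v(x_j)<0$ for some $j$, and we take $S=\{j\}$.
\end{proof}

This already treats the multidegrees that can accommodate the product $AB$. When there is an equation of degree at least four, the following statement overlaps with \cite{Hot26,BBPZ26,LZ25}. We include it for use in Corollary~\ref{cor:main}.

\begin{proposition}\label{prop:easy}
Let $X$ be a very general complete intersection of dimension $n\geq43$ in characteristic $0$ or $2$, whose multidegree dominates $(5)$, $(2,4)$ or $(3,3)$. Then no odd multiple of $\Delta_X$ admits a decomposition.
\end{proposition}

\begin{proof}
Choose $\cS$ with $N=n$. Take one more variable $w_0$, set $u_\emptyset=1$, and put
$$
J=u_{[1,m]}w_0^2+u_{[1,m]}w_0+\sum_{S\in\cV}u_S^2.
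$$
By Lemma~\ref{lem:core}, the equation $AB+H+J=0$, written in the coordinates $x,w$, defines a scheme over $\F_2[t]$ whose fibre at $t=0$ is
$$
\sum_{|S|\geq2}x^{S^-}w_S^2+hw_0^2+hw_0+\sum_{S\in\cV}(x^S)^2=0.
$$
Over $h\neq0$ the family is smooth along this fibre. By (S3) and Lemma~\ref{lem:interior}, Proposition~\ref{prop:obstruction} applies with $z_0=\mu=h$. By Lemma~\ref{lem:sp}, the quintic $\{AB+H+J=0\}\subset\A^{n+1}_{\F_2(t)}$ has a smooth open subscheme that does not satisfy (D). With an additional variable $\lambda$, this quintic is isomorphic to each of
$$
\{\lambda+B=\lambda A+H+J=0\},\qquad\{\lambda+A=\lambda B+H+J=0\}.
$$
In the coordinates $u,w_0,\lambda$ these have degrees $(2,4)$ and $(3,3)$. We conclude by Lemma~\ref{lem:verygeneral}.
\end{proof}

\subsection{A family of intersections of a cubic with eight quadrics}\label{sec:family}
Let $P$ be the following ordered set of thirteen monomials in $s,a,b,c,\lambda$:
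$$
1,\quad s,\quad a,\quad \frac sa,\quad b,\quad \frac sb,\quad c,\quad \frac sc,\quad \lambda bc,\quad \frac{s}{\lambda bc},\quad s^2,\quad \frac{ab}{s^2},\quad \frac{s^5}{ab}.
$$
To each $f\in P\setminus\{1\}$ we attach elements $\hat f,f_1,f_2,f_3\in P$ by the table
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
f&\hat f&f_1&f_2&f_3\\\hline
s&1&1&1&s^2\\
a,\ s/a,\ b,\ s/b,\ c,\ s/c,\ \lambda bc,\ s/(\lambda bc)&s/f&1&s&f\\
s^2&s&a&b&s^5/(ab)\\
ab/s^2,\ s^5/(ab)&s^3/f&s&s^2&f
\end{array}
$$
The following lemma is read off from the list and the table.

\begin{lemma}\label{lem:P}
\leavevmode
\begin{enumerate}
\item We have $\hat ff^2=f_1f_2f_3$, and both $f_1$ and $f_2$ precede $f$ in $P$.
\item The map $f\mapsto\hat f$ is a bijection $P\setminus\{1\}\to P\setminus\{s^2\}$.
\item If $\lambda$ is replaced by the square of a monomial, then the twelve elements of $P\setminus\{s^2\}$ have distinct classes, namely those of
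$$
1,\ s,\ a,\ sa,\ b,\ sb,\ c,\ sc,\ bc,\ sbc,\ ab,\ sab.
$$
In particular, the classes of $abc$, $sabc$, $ac$ and $sac$ do not occur.\qed
\end{enumerate}
\end{lemma}

Keep the family $\cS$ from Section~\ref{sec:quintic}. Enumerate it as $S_1,\dots,S_N$ with $S_N=[1,m]$, and put $S_0=\emptyset$. Choose a subset $I\subset P\setminus\{1,s^2\}$, so that $0\leq|I|\leq11$. Our affine space has the coordinates
$$
y_{i,p}\quad\big(0\leq i\leq N,\ p\in P,\ (i,p)\neq(0,1)\big),\qquad w_0,\qquad w_p\quad(p\in I).
$$
We set $y_{0,1}=1$. If $S=S_i$, we also write $y_{S,p}$ for $y_{i,p}$, and we identify $u_S$ with $y_{S,1}$.

\begin{definition}\label{def:equations}
Let $Q_1,\dots,Q_7$ be the quadrics
\begin{gather*}
y_{0,s^2}+y_{0,s}^2,\qquad y_{0,p}\,y_{0,s/p}+y_{0,s}\quad(p=a,\,b,\,c,\,\lambda bc),\\
y_{0,ab/s^2}\,y_{0,s^2}+y_{0,a}\,y_{0,b},\qquad y_{0,ab/s^2}\,y_{0,s^5/(ab)}+y_{0,s}\,y_{0,s^2},
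\end{gather*}
and let
$$
Q_8=y_{0,\lambda bc}+\sum_{j=1}^{m-1}t^{4\theta_1-4\theta_j}\,y_{\{j-1,j\},b}\;y_{\{j\},c}.
$$

Order the pairs $(i,f)$ with $1\leq i\leq N$ and $f\in P\setminus\{1\}$ lexicographically. Choose integers $\beta_{i,f}>4\theta_1$ such that each is more than twice as large as every later one. Let $U\subset P^3$ be the set of ten triples
$$
U=\big(\{1,s^2\}\times\{a,s/a\}\times\{c,s/c\}\big)\cup\big\{(b,\,s/a,\,c),\ (s/b,\,a,\,c)\big\}.
$$
Define the cubic $C=C_1+C_2+C_3$ by
\begin{align*}
C_1&=\sum_{i=1}^N\ \sum_{f\in P\setminus\{1\}}t^{-2\beta_{i,f}}\big(y_{i-1,\hat f}\;y_{i,f}^2+y_{i,f_1}\,y_{i,f_2}\,y_{i-1,f_3}\big),\\
C_2&=\sum_{G\in\cS,\ \ell(G)\geq1}t^{2\theta_{\ell(G)}-4\theta_1}\,y_{G,1}\,y_{G,a}\,y_{G,\lambda bc}+\sum_{S\in\cS,\ |S|\geq2}t^{-2\alpha_S}\,y_{S^-,a}\,y_{S,b}\,y_{S,c},\\
C_3&=y_{N,1}w_0^2+y_{N,s}w_0+\sum_{p\in I}y_{N,p}w_p^2+\sum_{S\in\cV}\ \sum_{(p,p',p'')\in U}y_{0,p}\,y_{S,p'}\,y_{S,p''}.
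\end{align*}
\end{definition}

These are nine equations in $n+9$ variables, where
\begin{equation}\label{eq:n}
n=13N+4+|I|.
\end{equation}

\begin{remark}\label{rem:delete}
If $I=\emptyset$, then the coordinate $y_{N,s^5/(ab)}$ occurs only in the last summand of $C_1$. We may delete this coordinate together with that summand. Everything below remains valid, with one term fewer in the equation of the special fibre. This variant has $n=13N+3$.
\end{remark}

\subsection{Specialization}\label{sec:special}
On the open set $y_{0,s}\neq0$, the equations $Q_1,\dots,Q_7$ force $y_{0,a},y_{0,b},y_{0,c},y_{0,\lambda bc}$ to be units, and they determine the remaining $y_{0,p}$. In the space of the coordinates $y_{0,p}$ they therefore cut out a torus $\Gm^5$ with coordinates $s,a,b,c,\lambda$, embedded by $y_{0,p}=p$.

In addition to \eqref{eq:subu}, we substitute
\begin{equation}\label{eq:suby}
y_{i,f}=f\,u_{S_i}+t^{\beta_{i,f}}w_{i,f},\qquad 1\leq i\leq N,\quad f\in P\setminus\{1\}.
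\end{equation}
Let
$$
\cO=\F_2\big[t,\ s^{\pm1},a^{\pm1},b^{\pm1},c^{\pm1},\lambda^{\pm1},\ x_1^{\pm1},\dots,x_m^{\pm1},\ w\big],
$$
where $w$ stands for all the variables $w_S,w_{i,f},w_0,w_p$. Over $\F_2(t)$, our substitutions identify $\Spec\cO$ with the open subscheme of $\{Q_1=\dots=Q_7=0\}$ on which $y_{0,s}x_1\cdots x_m\neq0$. Every $y_{i,p}$ lies in $\cO$, and
\begin{equation}\label{eq:cong}
y_{i,p}\equiv p\,u_{S_i}\pmod{t^{4\theta_1+1}\cO},\qquad y_{i,p}\equiv p\,x^{S_i}\pmod{t\cO}.
\end{equation}

\begin{lemma}\label{lem:C1}
We have $C_1\in\cO$ and
$$
C_1\equiv\sum_{i=1}^N\ \sum_{f\in P\setminus\{1\}}\hat f\,x^{S_{i-1}}\,w_{i,f}^2\pmod{t\cO}.
$$
\end{lemma}

\begin{proof}
Fix $(i,f)$ and put $\beta=\beta_{i,f}$. By \eqref{eq:suby}, the corresponding summand of $C_1$ is
$$
y_{i-1,\hat f}\,w_{i,f}^2+t^{-2\beta}\big(y_{i-1,\hat f}\,f^2u_{S_i}^2+y_{i,f_1}\,y_{i,f_2}\,y_{i-1,f_3}\big).
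$$
Consider one of the four variables $y_{i',p}$ in the parentheses. If $i'=0$ or $p=1$, it equals $pu_{S_{i'}}$. Otherwise $(i',p)$ precedes $(i,f)$ by Lemma~\ref{lem:P}(1), so the variable is congruent to $pu_{S_{i'}}$ modulo $t^{2\beta+1}\cO$. Modulo $t^{2\beta+1}\cO$, the expression in parentheses is therefore
$$
u_{S_{i-1}}u_{S_i}^2\big(\hat ff^2+f_1f_2f_3\big)=0.
$$
The lemma now follows from \eqref{eq:cong}.
\end{proof}

\begin{lemma}\label{lem:C2}
Both $Q_8$ and $C_2+aAQ_8$ lie in $\cO$, and
$$
Q_8\equiv bc(\lambda+x_1^2),\qquad C_2+aAQ_8\equiv abc\sum_{|S|\geq2}x^{S^-}w_S^2\pmod{t\cO}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:cong} we have $Q_8\in bc(\lambda+B)+t^{4\theta_1+1}\cO$. All exponents of $t$ in the definitions of $A$ and $C_2$ are at least $-4\theta_1$. Hence
$$
aAQ_8\in abc(\lambda A+AB)+t\cO,\qquad C_2\in abc(\lambda A+H)+t\cO.
$$
The sum lies in $abc(AB+H)+t\cO$, and we conclude by Lemma~\ref{lem:core}.
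\end{proof}

Since $C_3\in\cO$, we can define
$$
\cY=\{Q_8=C+aAQ_8=0\}\subset\Spec\cO.
$$
The generic fibre of $\cY\to\Spec\F_2[t]$ is an open subscheme of $\{Q_1=\dots=Q_8=C=0\}$. On the fibre $Y$ over $t=0$, the first equation reads $\lambda=x_1^2$. After eliminating $\lambda$, we find that $Y$ is the hypersurface
\begin{equation}\label{eq:Y}
\sum_{i,f}\hat fx^{S_{i-1}}w_{i,f}^2+\sum_{|S|\geq2}abc\,x^{S^-}w_S^2+\sum_{p\in I}ph\,w_p^2+hw_0^2+sh\,w_0+\sum_{\gamma\in\Gamma}\gamma=0
\end{equation}
in the product of the torus $\Gm^{4+m}$, with coordinates $s,a,b,c,x_1,\dots,x_m$, and the affine space with coordinates $w$. Here
$$
\Gamma=\{\gamma_0\cdot(x^S)^2:\ \gamma_0\in\Gamma_0,\ S\in\cV\},
$$
and $\Gamma_0$ consists of the ten distinct products $pp'p''$ with $(p,p',p'')\in U$:
\begin{equation}\label{eq:Gamma0}
\Gamma_0=\Big(\{1,s^2\}\cdot\Big\{ac,\ \frac{sc}{a},\ \frac{sa}{c},\ \frac{s^2}{ac}\Big\}\Big)\cup\Big\{\frac{sbc}{a},\ \frac{sac}{b}\Big\}.
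\end{equation}

Along $Y$, the Jacobian determinant of the two equations of $\cY$ with respect to $\lambda$ and $w_0$ is the unit $bc\cdot sh$. Thus an open neighbourhood $\cY^\circ\subset\cY$ of $Y$ is smooth over $\F_2[t]$ of relative dimension $n$.

\subsection{Proving that the special fibre does not satisfy (D)}

\begin{proposition}\label{prop:Y}
The scheme $Y$ defined by \eqref{eq:Y} does not satisfy \textup{(D)}.
\end{proposition}

\begin{proof}
We check the hypotheses of Proposition~\ref{prop:obstruction}, with $z_0=h$ and $\mu=sh$.

For (1), split the class of a monomial into its part in $s,a,b,c$ and its part in $x_1,\dots,x_m$. Recall that $\lambda=x_1^2$ is a square. There are three kinds of monomials to consider.
\begin{itemize}
\item The coefficients of $w_{i,f}^2$, $w_p^2$ and $w_0^2$ have the form $px^{S_i}$ with $0\leq i\leq N$ and $p\in P\setminus\{s^2\}$. By Lemma~\ref{lem:P}(2), each pair $(i,p)$ occurs at most once. The $x$-part of the class determines $i$, and the other part determines $p$ by Lemma~\ref{lem:P}(3).
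\item The coefficients $abc\,x^{S^-}$ have distinct classes by (S3). Their part in $s,a,b,c$ is the class of $abc$.
\item By \eqref{eq:Gamma0}, every element of $\Gamma$ has the class of $ac$, $sac$ or $sabc$.
\end{itemize}
By Lemma~\ref{lem:P}(3), no class is shared between two different kinds. This proves (1).

For (2), we have $\mu^2/z_0=s^2h$. The convex hull of $\Gamma$ is the product of the convex hull of $\Gamma_0$ in $\mathbb{R}^4$ and the polytope of Lemma~\ref{lem:interior}. It therefore suffices to show that $s^2$ is an interior point of the first factor. The first eight monomials in \eqref{eq:Gamma0} are the vertices of a three-dimensional parallelepiped with centre $s^2$. It lies in the hyperplane where the exponent of $b$ is zero, and the last two monomials lie on opposite sides of this hyperplane. This proves (2).
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
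Since $n\geq562=13\cdot43+3$, there is an integer $N\geq43$ with $13N+3\leq n\leq13N+15$. Choose $\cS$ with $N$ members. By \eqref{eq:n} and Remark~\ref{rem:delete}, a suitable choice of $I$ yields eight quadrics and one cubic in $n+9$ variables over $\F_2(t)$.

By Proposition~\ref{prop:Y} and Lemma~\ref{lem:sp}, the generic fibre of $\cY^\circ$ does not satisfy (D). It is a smooth open subscheme of dimension $n$ of the zero scheme of these nine equations. Lemma~\ref{lem:verygeneral} now shows that no odd multiple of $\Delta_X$ admits a decomposition. The remaining assertions follow from Section~\ref{sec:dec}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose that $X$ is not an intersection of quadrics. Proposition~\ref{prop:easy} excludes all multidegrees except $(4)$ and $(2,\dots,2,3)$. By \cite[Theorem 1.1]{BBPZ26}, a very general quartic hypersurface of positive dimension in characteristic different from $2$ has no decomposition of the diagonal. In the case $(2,\dots,2,3)$, Theorem~\ref{thm:main} shows that there are at most seven quadrics.
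\end{proof}

\begin{remark}
The constants in Theorem~\ref{thm:main} come from the construction. Seven quadrics cut out the five-dimensional torus embedded by $P$, and the eighth imposes $\lambda=B$. A smaller set with the properties in Lemma~\ref{lem:P} could lower both the number of quadrics and the bound on the dimension. This alone would not reach $(2,3)$ complete intersections or cubic hypersurfaces, because the construction uses separate quadrics for these two tasks. Characteristic $2$ is used in Lemmas~\ref{lem:core} and~\ref{lem:C1}, where it removes the cross term of each square.
\end{remark}

\end{document}
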